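\documentclass{article}
\usepackage{amsmath,amssymb,latexsym,a4}
\newcommand{\qed}{\unskip\nobreak\hfill\mbox{ $\Box$}\par\medskip}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\V{{\mathbb V}}
\def\Qb{\overline{\mathbb Q}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\s{{\mathfrak s}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\Ad{{\rm Ad}\,}
\def\Aut{{\rm Aut}}
\def\End{{\rm End}\,}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}

\title{Restrictions of A-hypergeometric systems\\
and a uniform geometric Zilber--Pink theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the curves along which an A-hypergeometric system loses monodromy
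satisfy one algebraic condition on their tangents, the same for all non-resonant complex
parameters, apart from finitely many exceptional monodromy representations. This follows
from a geometric Zilber--Pink theorem which holds simultaneously for all local systems of
bounded rank on a given variety that come from Euler integrals or from integral
variations of Hodge structure.
\end{abstract}

\section{Introduction}
Fix a finite set $A=\{a_1,\ldots,a_N\}$ which generates $\Z^r$ and lies in an affine
hyperplane not through the origin. For $\alpha\in\C^r$ the {\it A-hypergeometric system}
$H_A(\alpha)$ in the variables $v_1,\ldots,v_N$ consists of the equations
$$\Big(\sum_j a_jv_j\partial_j-\alpha\Big)\Phi=0,\qquad
(\partial^u-\partial^w)\Phi=0\quad\hbox{whenever }\sum_j u_ja_j=\sum_j w_ja_j .$$
It is {\it non-resonant} if $\alpha+\Z^r$ avoids the complex span of every facet of the cone
generated by $A$. Its solutions then form a local system of rank ${\rm Vol}(A)$ on
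the open set $U\subset(\C^*)^N$ where the principal $A$-determinant does not vanish.
Our starting point is \cite[Thms 2.10, 2.11]{GKZ}.

\begin{theorem}[GKZ, 1990]\label{gkz}
For non-resonant $\alpha$ this local system is irreducible. It is isomorphic to the
twisted homology of the Euler integral attached to the Laurent polynomial $\sum_jv_jx^{a_j}$.
\end{theorem}

Beukers \cite{Be} found an elementary proof of the irreducibility and a partial converse.
The converse was completed by Schulze and Walther \cite{SW}, see also Saito \cite{Sa}.

In most applications the $v_j$ are not independent, but run over a curve. On a general
curve nothing changes, by the Lefschetz theorem. On special curves the system can become
reducible, or its monodromy group can drop. The classical reduction and transformation
formulas for hypergeometric functions are instances of this. A priori such curves may have
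any degree, and each new $\alpha$ may bring new ones. We show that they can be controlled
for all $\alpha$ at once.

Let $\s(\alpha)$ be the derived algebra of the Lie algebra of the Zariski closure of
the monodromy group. On a finite cover of $U$, depending only on $A$, the monodromy acts on each
simple ideal of $\s(\alpha)$ by inner automorphisms. We call these representations the
{\it factors} of $H_A(\alpha)$.

\begin{theorem}\label{hyper}
For every $A$ there exist a proper Zariski closed subset $E$ of the tangent bundle of $U$
and a finite list of representations with the following property. Let $\alpha\in\C^r$ be
non-resonant and suppose that no factor of $H_A(\alpha)$ is in the list. Let $C\subset U$ be an
irreducible algebraic curve which, at some smooth point, has a tangent vector outside $E$.
Then the Lie algebra of the Zariski closure of the monodromy along $C$ contains $\s(\alpha)$.
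In particular, if $H_A(\alpha)$ is irreducible on every finite cover of $U$, then it is
irreducible on $C$.
\end{theorem}

The list cannot be omitted. Picard's case of Appell's $F_1$ uniformises an arithmetic ball
quotient, and it becomes reducible on a set of Shimura curves whose tangents are dense.

Theorem \ref{hyper} is a special case of a statement about arbitrary varieties.
Let $S$ be a smooth connected quasi-projective complex variety of dimension $d\ge1$.
Subvarieties are smooth, connected and locally closed, unless we call them closed.
A {\it fibration} of $S$ is a smooth surjective morphism from a dense open subset of $S$ which
has connected fibres and is topologically locally trivial.

A {\it simple representation} is a homomorphism $\rho:\pi_1(S)\to G$ with Zariski dense image
in a complex simple algebraic group of adjoint type. Its {\it dimension} is $\dim G$.
Its {\it degree} is the degree over $\Q$ of its {\it trace field}, the field generated by the traces of
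$\Ad\rho$. We call $\rho$ and $\rho'$ isomorphic if $\Ad\rho\cong\Ad\rho'$.

\begin{definition}\label{types}
A simple representation $\rho$ is of {\rm Hodge type} if $\Ad\rho$ is a summand of
$\V\otimes\C$ for a polarisable variation of $\Z$-Hodge structure $\V$ on $S$.

Let $S'\subset S$ be dense and open, and let $\pi:X\to S'$ be the complement of a relative
normal crossing divisor in a smooth projective $S'$-scheme. Let $u_1,\ldots,u_r$ be units on $X$.
For $\alpha\in\C^r$ let $L_\alpha$ be the local system spanned by
$u_1^{\alpha_1}\cdots u_r^{\alpha_r}$, and put $V_\alpha=\bigoplus_kR^k\pi_*L_\alpha$.
We say that $\rho$ is of {\rm Euler type} if, for some such data, $\Ad\rho|_{S'}$ is a subquotient of
$\End V_\alpha$.
\end{definition}

We put no bound on the rank of $\V$, nor on $X$, $r$ or $\alpha$. So the definition covers all
Picard--Fuchs equations and all Euler integrals with complex exponents. Here is our main result.

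\begin{theorem}\label{main}
Given $S$ and $n$, there exist an integer $D$, a dense open set $S^0\subset S$ and
finitely many fibrations $f_1,\ldots,f_t$ of $S$, whose domains contain $S^0$, with the following property.
Call a simple representation of dimension $\le n$ {\rm exceptional} if it is of Hodge type and has
degree $\le D$. Up to isomorphism there are only finitely many of these.
Let $\rho,\rho'$ be non-exceptional simple representations of dimension $\le n$,
both of Hodge type or both of Euler type. Let $Z\subset S^0$ be any subvariety. Then:
\begin{enumerate}
\item Either $\rho(\pi_1(Z))$ is Zariski dense, or $Z$ lies in a fibre of some $f_i$ on whose
fibres $\rho$ is trivial.
\item If $\rho$ and $\rho'$ are Zariski dense and isomorphic on $Z$, then they are isomorphic on $S$.
\end{enumerate}
\end{theorem}

Call an irreducible closed subvariety {\it special} for $\rho$ if, on its smooth locus, the image of $\rho$ is
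infinite, and is either not Zariski dense or has a smaller trace field.

\begin{corollary}\label{special}
Given $S$ and $n$, there is one finite set of closed subvarieties of $S$ which contains all maximal special
subvarieties of all but finitely many representations of Hodge type of dimension $\le n$.
\end{corollary}

\begin{corollary}\label{transf}
Given $S_1,S_2$ and $n$, there are finitely many irreducible closed subvarieties
$W_j\subset S_1\times S_2$ with the following property. Let $\rho_1,\rho_2$ be representations of Euler
type of dimension $\le n$ on $S_1,S_2$, each outside a fixed finite set. Suppose they become isomorphic on a
subvariety $Z\subset S_1\times S_2$ dominating both factors. Then $Z$ lies in some $W_j$ on whose smooth locus they are
already isomorphic.
\end{corollary}

When $S_1,S_2$ are curves this says that only finitely many algebraic transformations occur.
For the Gauss function it accounts for the finiteness of the list of Kummer and Goursat (see \cite{Vi}).
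Arithmetic triangle groups have infinitely many modular correspondences, so they are among the exceptions,
and we recover their finiteness, due to Takeuchi \cite{Ta}.

For a single integral variation of Hodge structure, Baldi, Klingler and Ullmo \cite{BKU} proved that the
maximal atypical special subvarieties of positive period dimension lie in finitely many families.
Baldi and Urbanik \cite{BUr} made this effective and extended it to mixed variations, using the
Ax--Schanuel theorem of \cite{BCFN}. They also announce there a uniform version of their result for
mixed variations. As far as we know, earlier results do not apply to infinitely many local
systems with trace fields of unbounded degree, where the integral variations have unbounded rank.
Note also that Theorem \ref{main} has no atypicality hypothesis, and that for complex $\alpha$
there is in general no Hodge structure.

Our proof runs as follows. Breuillard's height gap shows that a representation of
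large degree has many non-unitary Galois conjugates. Taking $d$ of them together makes every drop
of monodromy atypical. These $d$-tuples lie in one algebraic family of connections.
We apply Ax--Schanuel to a very general member of that family, which need not carry a Hodge structure.
The use of Galois conjugates to create atypicality is taken from the work of Baldi and Ullmo
\cite{BUl} on a single non-arithmetic ball quotient. Section \ref{leaves} adapts the strategy of
\cite{BKU,BUr} to a varying connection, and Section \ref{complex} uses an argument of
Simpson \cite{Si}. We do not obtain explicit bounds for $D$ or $E$, and we say nothing about
isolated points of the Hodge locus.

We use two facts on products of adjoint simple groups. By the lemma of Goursat and Ribet, pairwise
non-isomorphic simple representations have jointly Zariski dense image. Secondly, the tuples
which generate a Zariski dense subgroup form a Zariski open set \cite[Prop 8.2]{AB}.

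\section{Period maps}
Let $\V$ be a polarisable variation of $\Z$-Hodge structure on a smooth variety, and let $M$ be the
identity component of the Zariski closure of its monodromy group. We recall some standard consequences
of the theorem of the fixed part, see \cite[\S7]{Sc} and \cite{An}. The local system $\V\otimes\Q$ and the group $M$ are semisimple.
The Lie algebra of $M$ is a subvariation of $\End\V\otimes\Q$. The derivative of the period map kills the
$M$-invariant tensors, so on the universal cover the Hodge filtration stays in one $M$-orbit.

Let $\rho$ be of Hodge type, with $\Ad\rho$ a summand of $\V\otimes\C$. Then $\g={\rm Lie}\,G$ is
a quotient, hence a simple ideal, of ${\rm Lie}\,M_\C$. The Hodge grading is given by a connected
group of automorphisms, so it preserves this ideal. Therefore the flat bundle of Lie algebras $\G$
attached to $\Ad\rho$ is a polarised complex variation $\G=\bigoplus_p\G^p$ with
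$[\G^p,\G^q]\subset\G^{p+q}$. This structure does not depend on $\V$ \cite[1.13]{D2}.
Since $\G$ is irreducible, Griffiths transversality shows that the grading has no gaps.
Hence $\G^p=0$ for $|p|>\dim G$. We call $\rho$ {\it unitary} if $\G=\G^0$. In that case the monodromy
preserves the Hodge norm.

We give $\G$ the algebraic structure for which it has regular singularities.
Then $F^0=\bigoplus_{p\ge0}\G^p$ is an algebraic subbundle of parabolic subalgebras \cite{Sc}.
Let $P$ be the flat principal $G$-bundle of $\rho$, whose points are frames $p:\g\to\G_x$. The {\it period map}
$$\phi:P\to\F,\qquad \phi(p)=p^{-1}(F^0)$$
is a morphism to a flag variety $\F$ of $G$, and $\phi(pg)=g^{-1}\phi(p)$.
We have $\dim\F>0$ exactly when $\rho$ is non-unitary. For a tuple of representations we use the same
letters $G,P,\F,\phi$ for the products.

\begin{lemma}\label{orbit}
Let $\rho$ be a representation of Hodge type of dimension $\le n$, or a pair of such. Let $Z\subset S$ be a subvariety and
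$H$ the identity component of the Zariski closure of $\rho(\pi_1(Z))$.
\begin{enumerate}
\item The Lie algebra $\h$ is semisimple and graded, and $\phi$ maps a leaf of $P|_Z$ into one $H$-orbit.
\item Up to translation by $G$, only finitely many orbits occur as $\rho$ and $Z$ vary.
\item If $G$ is simple, $\rho$ is non-unitary and $H\ne G$, the orbit has positive codimension in $\F$.
\end{enumerate}
\end{lemma}

{\bf Proof}. For (1) apply the facts above to $\V|_Z$, taking a direct sum of two variations in the case of a pair,
and project to $G$.

There are finitely many $G$, and each has finitely many conjugacy classes of semisimple subalgebras $\h$.
The grading is given by a semisimple element of $\g$ which normalises $\h$ and has integral eigenvalues in $[-n,n]$.
Up to conjugation by the normaliser of $\h$ there are finitely many such elements. This proves (2).

If the orbit is open then $\h+F^0=\g$, so $\h^p=\g^p$ for all $p<0$. The Killing forms show that
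$\dim\h^p=\dim\h^{-p}$ and $\dim\g^p=\dim\g^{-p}$. So $\h$ contains all $\g^p$ with $p\ne0$.
These generate a non-zero ideal of $\g$, hence $\h=\g$. This proves (3).
\qed

\section{Galois conjugates}
We give each $G$ its split model over $\Q$ and write $\rho^\sigma=\sigma\circ\rho$ for $\sigma\in\Aut(\C)$.
Let $\rho$ be of Hodge type. All $\rho^\sigma$ have the same kernel, and all $\Ad\rho^\sigma$ are
summands of the same $\V\otimes\C$. So the trace field $K$ is a number field, the traces are
algebraic integers, and the isomorphism classes of the conjugates correspond to the embeddings $K\to\C$.

For a finite set $\Gamma$ of $m\times m$ matrices over a number field $L$ put
$$h(\Gamma)={1\over[L:\Q]}\sum_v n_v\log^+\max_{\gamma\in\Gamma}\|\gamma\|_v,\qquad
\hat h(\Gamma)=\lim_{k\to\infty}{h(\Gamma^k)\over k}.$$
Here $v$ runs over the places of $L$, with local degrees $n_v$ and standard operator norms $\|\cdot\|_v$.
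The following is the main theorem of \cite{Br}.

\begin{theorem}[Breuillard]\label{gap}
There is $\epsilon(m)>0$ such that $\hat h(\Gamma)>\epsilon(m)$ whenever $\Gamma\subset GL_m(\Qb)$
generates a strongly irreducible group which is not virtually solvable.
\end{theorem}

\begin{proposition}\label{conj}
Fix $S$ and $n$ and consider representations of Hodge type of dimension $\le n$.
For each $D$ only finitely many have degree $\le D$. Moreover there is $c>0$, depending only on $S$ and $n$, such that
for each $\rho$ a proportion at least $c$ of the conjugates is non-unitary.
\end{proposition}

{\bf Proof}. Fix a finite symmetric set of generators of $\pi_1(S)$. Since period maps decrease distances,
there is $R=R(S,n)>1$ such that, in every polarised complex variation of rank $\le n$, each generator has
operator norm $\le R$ for the Hodge norm at the base point \cite[\S1]{D2}.

The first assertion now follows as in \cite{D2}. A semisimple representation of rank $\le n$ is determined by the traces
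of finitely many fixed words. Here these traces are algebraic integers of bounded degree whose conjugates are bounded.

For the second assertion choose a number field $L\supset K$ such that $\Ad\rho$ is realised on a free
module over the integers of $L$. Let $\Gamma$ be the image of the generators. Theorem \ref{gap} applies
because $G$ is simple and connected. The finite places do not contribute to $\hat h(\Gamma)$.
An embedding $L\to\C$ contributes $0$ if its conjugate is unitary, and at most $\log R/[L:\Q]$ otherwise.
So we can take $c=\min_{m\le n}\epsilon(m)/\log R$.
\qed

\section{Bounded families}
By a {\it family} over a variety $B$ we mean a principal $G$-bundle $P\to S\times B$, with a flat
algebraic connection in the direction of $S$ and an equivariant morphism $\phi:P\to\F$ to a flag
variety of $G$. We require each member $P_b$ to have regular singularities and denote its monodromy by $\rho_b$.
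We do not require $\phi_b$ to be a period map.

\begin{proposition}\label{bounded}
Given $S$ and $n$, there are finitely many families such that every representation of Hodge type
of dimension $\le n$, together with its period map, is a member of one of them.
\end{proposition}

{\bf Proof}. We may fix $G$. Choose a smooth projective compactification $\bar S$ whose boundary $Y=\sum Y_j$ has
simple normal crossings. Fix a very ample divisor and compute degrees on a general complete
intersection curve $C$. Put $e=Y\cdot C$. Let $\bar\G$ be Deligne's extension of $\G$, whose
residues have eigenvalues in $[0,1)$ \cite{D1}. Its sections are those of at most logarithmic growth in a flat frame,
so the Lie bracket extends to $\bar\G$.

We first show that the bundles $\bar\G$ form a bounded set. By the residue theorem $-ne\le\deg\bar\G\le0$.
By the Lefschetz theorem the connection is irreducible on $C$. Hence for each proper non-zero step $W$ of the
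Harder--Narasimhan filtration of $\bar\G|_C$, the linear map
$$W\to(\bar\G|_C/W)\otimes\Omega^1_C(\log Y)$$
is non-zero. So consecutive slopes differ by at most $\deg\Omega^1_C(\log Y)$, and the slopes of all subsheaves of
$\bar\G$ are bounded above. By \cite[App B]{EV} the Chern character of $\bar\G$ is a linear combination of
fixed classes supported on the intersections of the $Y_j$. The coefficients are traces of products
of at most $d$ commuting residues, so they are bounded. As Chern classes are integral, only finitely
many Hilbert polynomials occur. Torsion free sheaves with given Hilbert polynomial and
bounded maximal slope form a bounded set \cite[Thm 3.3.7]{HL}.

Next let $\bar F^0\subset\bar\G$ be the saturated extension of $F^0$. On a finite cover of $C$ with unipotent local monodromy,
the canonical extension of $F^0$ has degree $\ge0$ by Griffiths' curvature formula \cite{Gr,Pe}.
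The pullback of $\bar F^0$ contains this extension twisted by the pullback of $-Y$.
Hence $\deg\bar F^0\ge-ne$. So the torsion free quotients $\bar\G/\bar F^0$ have degree $\le ne$, and
they form a bounded set by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}.

Thus the pairs $(\bar\G,\bar F^0)$ occur in a flat family over a scheme of finite type.
After stratifying that scheme, we can also parametrise by a scheme of finite type the choice of a logarithmic connection,
a bracket, and a frame at the base point $s_0$. We impose the following constructible conditions: the connection is
flat, the bracket is horizontal, the frame is an isomorphism of Lie algebras with $\g$, and $F^0$ is a
subbundle of parabolic subalgebras over $S$. Cut the resulting set into finitely many smooth
connected pieces $B$, and keep those which contain one of our representations.

The isomorphisms of $\g$ with the fibres form a principal $\Aut(\g)$-bundle on $S\times B$.
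Its quotient by $G$ is a finite \'etale cover of $S\times B$. The sheet given by the frame is fixed by $\pi_1(B)$.
It is also fixed by $\pi_1(S)$, since some member has monodromy in $G$. So it defines a section, whose preimage is
the required $G$-bundle $P$. We put $\phi(p)=p^{-1}(F^0)$.
\qed

\section{Atypical leaves}\label{leaves}
We need three tools. The first is \cite[Thm A]{BCFN}, in the case of semisimple groups.

\begin{theorem}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo]\label{as}
Let $G$ be connected and semisimple, and let $P\to X$ be a principal $G$-bundle with a flat algebraic connection whose
leaves are Zariski dense. Let $\cal V$ be an irreducible, locally closed analytic subset of a leaf, with
Zariski dense projection to $X$. Then the Zariski closure of $\cal V$ has dimension at least
$\dim{\cal V}+\dim G$.
\end{theorem}

We say that a property holds for {\it very general} subvarieties $X\subset S$ if there are countably many proper closed
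subsets $\Delta_i\subset S$ such that it holds whenever $X$ is contained in no $\Delta_i$.
The second tool is the existence of Shafarevich maps \cite[Thm 4.1]{Ko}.

\begin{theorem}[Koll\'ar]\label{kollar}
For each normal subgroup $\Lambda\subset\pi_1(S)$ there is a fibration $f$ of $S$ which is constant on
a very general subvariety $X$ if and only if $\pi_1(X)$ has finite image in $\pi_1(S)/\Lambda$.
\end{theorem}

The third is a well known observation, also used in \cite{Ko}.

\begin{lemma}\label{normal}
For very general $X$, the image of $\pi_1(X)$ in $\pi_1(S)$ is normalised by a subgroup of finite index.
\end{lemma}

{\bf Proof}. We may replace $X$ by the smooth locus of its closure. By countability of the
components of the Hilbert scheme and by generic local triviality \cite[Cor 5.1]{Ve}, these loci are the
fibres of countably many topologically locally trivial families ${\cal X}\to T$ with $\cal X$ smooth and connected.
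Let the $\Delta_i$ be the closures of the images of those $\cal X$ which do not dominate $S$. If $\cal X$
dominates $S$, the image of $\pi_1({\cal X})$ has finite index. It normalises the image of the fundamental group of a fibre.
\qed

Now consider a family over $B$ with $G=G_1\times\cdots\times G_s$ and $\F=\F_1\times\cdots\times\F_s$,
where each $G_j$ is adjoint simple and $\dim\F_j>0$. For $J\subset\{1,\ldots,s\}$ denote the partial products by $G_J$ and $\F_J$.
Suppose that $\{1,\ldots,s\}$ is divided into {\it classes}. We call $b\in B$ {\it admissible} if
\begin{itemize}
\item $\rho_b$ is Zariski dense in $G$,
\item each component $\rho_{b,j}$ is of Hodge type, with period map $\phi_{b,j}$,
\item components in the same class have the same kernel.
\end{itemize}
Let $O\subset\F$ be Zariski closed. We call $(b,Z)$ an {\it $O$-pair} if $b$ is admissible, $Z\subset S$ is a
subvariety, and $\phi$ maps some leaf of $P_b|_Z$ into $O$.

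\begin{proposition}\label{key}
Suppose that for every non-empty union of classes $J$, every slice $O\cap(\F_J\times\{y\})$ has
codimension at least $d$ in $\F_J$. Then there exist a dense open set $S^0$ and finitely many fibrations, whose
domains contain $S^0$, with the following property. For every $O$-pair $(b,Z)$ with $Z\subset S^0$, one of these
fibrations is constant on $Z$, and $\rho_b$ is trivial on its fibres.
\end{proposition}

{\bf Proof}. By Noetherian induction we may assume the result for every proper closed subset of $B$.
So we may suppose that $B$ is smooth and irreducible, and that the admissible points are Zariski dense in $B$.

Put $\Lambda_j=\bigcap_{b\in B}\ker\rho_{b,j}$ and $\Lambda=\bigcap_j\Lambda_j$. Locally on $B$ the
monodromy depends holomorphically on $b$. So outside a countable union of proper analytic subsets of $B$, the image of
$\rho_b$ is Zariski dense and $\ker\rho_{b,j}=\Lambda_j$ for all $j$. We call such $b$ {\it generic}.
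A generic point need not be admissible.

\medskip
{\it Step 1. For generic $b$ and very general $X$, the Zariski closure of $\rho_b(\pi_1(X))$ is $G_J$
for a union of classes $J$. The sets $\Delta_i$ do not depend on $b$.}

By Lemma \ref{normal} the closure is normal in $G$, so it equals $G_J$ for some $J$. Let $j\notin J$ and
let $j'$ be in the class of $j$. Then $\pi_1(X)$ maps into $\Lambda_j$. Hence for every admissible $b'$ the
representations $\rho_{b',j}$ and $\rho_{b',j'}$ are trivial on $X$. By Lemma \ref{orbit}(1), $\phi_{b',j'}$ is
constant on the leaves over $X$. This says that $d\phi_{b',j'}$ kills the horizontal lifts of $TX$, which is a
Zariski closed condition on $b'$. Therefore it also holds for $b$. So $\rho_{b,j'}(\pi_1(X))$ fixes a point of
$\F_{j'}$, and $j'\notin J$.

\medskip
Let $f$ be the fibration which Theorem \ref{kollar} attaches to $\Lambda$. A generic $\rho_b$ has finite image on a
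very general fibre, hence trivial image by Step 1. So the fundamental groups of the fibres map into $\Lambda$,
and {\it every} $\rho_b$ is trivial on them.

For every $O$-pair $(b,Z)$ take a leaf of $P_b|_Z$ which maps into $O$. Mark those of its points which lie over an $x$ in the domain
of $f$ with $df|_{T_xZ}\ne0$.

\medskip
{\it Step 2. No irreducible component $\Sigma$ of the Zariski closure of the marked points in $P$ dominates both $S$ and $B$.}

Suppose that $\Sigma$ does. Let $p\in P$ lie over $(x,b)$, with $x$ in the domain of $f$. Every $k$-jet of an arc in $S$ at $x$ has a unique
horizontal lift to $P_b$ at $p$, which depends algebraically on $p$ and the jet. For $k\ge1$ let $I_k(p)$ be the set of
$k$-jets whose lift maps into $O$ and whose tangent vector is not killed by $df$.
The set of $p$ with $I_k(p)\ne\emptyset$ is constructible. It contains the marked points, as we see by taking arcs in $Z$.
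So it contains a dense open subset of $\Sigma$. By Baire's theorem there is $p\in\Sigma$ such that all
$I_k(p)$ are non-empty, $b$ is generic, and $x$ lies in none of the sets $\Delta_i$ of Theorem \ref{kollar} and Lemma \ref{normal}.

Over $\C$ a decreasing sequence of non-empty constructible sets has non-empty intersection.
So we can successively choose compatible elements of the $I_k(p)$. They give a formal arc at $p$ in the
leaf $\cal L$ of $P_b$ through $p$. The analytic functions on $\cal L$ which vanish on this arc form a prime ideal.
It defines an irreducible analytic germ ${\cal V}\subset{\cal L}\cap\phi^{-1}(O)$ on which $f$ is not constant.
In particular $\dim{\cal V}\ge1$.

The Zariski closure of the projection of $\cal V$ to $S$ is irreducible and contains $x$. Let $X$ be its
smooth locus, and replace $\cal V$ by the part over $X$ of an irreducible representative. Then $X$ is very general and
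$f$ is not constant on $X$. So $\rho_b(\pi_1(X))$ is infinite. By Step 1 its closure is $G_J$ for a
non-empty union of classes $J$.

Let $P_X$ be the Zariski closure of the leaf of $P_b|_X$ which contains $\cal V$. Since the singularities
are regular, $P_X$ is a principal $G_J$-bundle over $X$. On each fibre of $P_X$ the map $\phi$ is an orbit map
onto some $\F_J\times\{y\}$. Our hypothesis on the slices gives
$$\dim\big(P_X\cap\phi^{-1}(O)\big)\le\dim X+\dim G_J-d\le\dim G_J.$$
But this algebraic set contains $\cal V$, so by Theorem \ref{as} its dimension is at least $1+\dim G_J$.
This contradiction proves Step 2.

\medskip
By Step 2 there are proper closed subsets $S_1\subset S$ and $B_1\subset B$ such that each marked point lies over $S_1$
or over $B_1$. Let $(b,Z)$ be an $O$-pair with $b\notin B_1$, with $Z$ in the domain of $f$ and disjoint from $S_1$.
It has no marked points, so $f$ is constant on $Z$. The pairs with $b\in B_1$ are covered by the induction hypothesis.
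\qed

\section{Representations of Hodge type}\label{hodge}
We now prove Theorem \ref{main} for representations of Hodge type. Let $c$ be as in Proposition \ref{conj} and
choose $D\ge4d/c$. By that proposition there are finitely many exceptional representations.

Suppose that $\rho$ has degree $>D$ and is not Zariski dense on $Z$. Choose non-unitary, pairwise non-isomorphic conjugates
$\rho^{\sigma_1},\ldots,\rho^{\sigma_d}$. They are jointly dense and have the same kernel.
So they define an admissible point $b$ in a product of $d$ families from Proposition \ref{bounded}, with a single class.
No $\rho^{\sigma_i}$ is dense on $Z$. By Lemma \ref{orbit}, its period map sends a leaf over $Z$ into a proper closed subset
$O_i\subset\F_i$, which we may take from a fixed finite list. The product $O=O_1\times\cdots\times O_d$ has
codimension $\ge d$, and $(b,Z)$ is an $O$-pair. Only finitely many families and sets $O$ occur.
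Applying Proposition \ref{key} to each of them, we obtain part 1.

Next suppose that $\rho,\rho'$ have degree $>D$ and are not isomorphic, but are dense and isomorphic on $Z$. We choose
$\sigma_1,\ldots,\sigma_d$ such that each $\rho^{\sigma_i}$ is non-unitary and the $2d$ representations
$\rho^{\sigma_i},\rho'^{\sigma_i}$ are pairwise non-isomorphic. This can be done one step at a time.
Among the embeddings $\sigma$ of the compositum of the two trace fields, a proportion $\ge c$ makes $\rho^\sigma$ non-unitary.
The proportion for which $\rho^\sigma$ or $\rho'^\sigma$ is among the fewer than $2d$ representations already chosen
is less than $4d/D\le c$. Finally $\rho^\sigma\not\cong\rho'^\sigma$ for all $\sigma$.

We get an admissible point $b$ in a product of $2d$ families. There are two classes, formed by the conjugates of $\rho$ and of $\rho'$.
On $Z$ the Zariski closure of the image of $(\rho^{\sigma_i},\rho'^{\sigma_i})$ is the graph of an isomorphism.
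Its Lie algebra is graded by Lemma \ref{orbit}(1), so the isomorphism respects the gradings.
Hence $\rho'^{\sigma_i}$ is also non-unitary, and the orbit $O_i$ is the graph of an isomorphism
$\F_i\to\F_i'$. Again we may take $O_i$ from a fixed finite list. The product $O$ of the $O_i$ has codimension $\ge d$.
If $J$ is one of the two classes, the slices of $O$ are points and $\dim\F_J\ge d$.
So Proposition \ref{key} applies, and we shrink $S^0$ accordingly. If $Z\subset S^0$, it shows that $\rho$ is trivial on $Z$,
which is absurd. This proves part 2.
\qed

{\bf Proof} of Corollary \ref{special}. Apply the above to $S$, then to the smooth loci of the components of
$S\setminus S^0$, and so on. We obtain finitely many irreducible closed subvarieties $W_j$, with open subsets $W_j^0$ covering $S$,
and constants $D_j$. Let $\rho$ have degree greater than all $D_j$ and let $Z$ be special for $\rho$.
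A dense open subset $Z'$ of the smooth locus of $Z$ lies in some $W_j^0$.

Suppose $W_j$ is not special. The image of $\rho$ on its smooth locus is infinite, so it is dense and has the
same trace field $K$ as $\rho$. By part 1, $\rho$ is dense on $Z'$. By part 2, $\rho$ and $\rho^\sigma$ are not isomorphic on $Z'$
unless $\sigma$ fixes $K$ pointwise. So the trace field on $Z'$ is $K$, and $Z$ is not special.
Hence $W_j$ is special, and $Z=W_j$ if $Z$ is maximal.
\qed

\section{Complex parameters}\label{complex}
We show that the same $D$, $S^0$ and $f_i$ serve for representations of Euler type.
Write $\chi=\exp(2\pi i\alpha)\in(\C^*)^r$. The following lemma and its proof are essentially due to Simpson \cite{Si}.

\begin{lemma}\label{torsion}
Let ${\cal C}\subset(\C^*)^r$ be a non-empty constructible set defined over $\Qb$. Suppose that the set of $\alpha$ with
$\exp(2\pi i\alpha)\in\cal C$ is stable under $\Aut(\C/\Qb)$. Then it contains a point of $\Q^r$.
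\end{lemma}

{\bf Proof}. Let $\exp(2\pi i\alpha)\in\cal C$ and let $W$ be the smallest closed $\Qb$-subvariety of $\C^r$ containing $\alpha$.
The conjugates of $\alpha$ are the $\Qb$-generic points of $W$, and these are dense in the usual topology.
So $\exp(2\pi iW)$ lies in the Zariski closure $\bar{\cal C}$. By Ax's theorem \cite{Ax} the Zariski closure of
$\exp(2\pi iW)$ is a coset of a subtorus $T$. Since $W$ has a point $\beta\in\Qb^r$, this coset is $\exp(2\pi i\beta)T$.

Thus $\cal C$ is covered by countably many cosets of this form, all inside $\bar{\cal C}$.
Hence each irreducible component of $\bar{\cal C}$ is one of them. A component is defined over $\Qb$.
So for every character $m\in\Z^r$ which is trivial on $T$, both $m\cdot\beta$ and $\exp(2\pi i\,m\cdot\beta)$ are algebraic.
By the Gelfond--Schneider theorem $m\cdot\beta\in\Q$. Therefore torsion points are Zariski dense in $\bar{\cal C}$, and one of them lies in $\cal C$.
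\qed

\begin{lemma}\label{rational}
If $\alpha\in\Q^r$ in Definition \ref{types}, then $\rho$ is of Hodge type.
\end{lemma}

{\bf Proof}. Adjoining roots of the $u_i$ gives a finite \'etale cover of $X$, and $V_\alpha$ is a summand of its cohomology over $S'$.
After shrinking $S'$ this cohomology is a graded-polarisable integral variation of mixed Hodge structure.
So the irreducible local system $\Ad\rho|_{S'}$ is a summand of $\V\otimes\C$, where $\V$ is a graded piece of
the endomorphisms of that variation. The part of $\V\otimes\Q$ on which the kernel of $\pi_1(S')\to\pi_1(S)$ acts trivially is a sum of isotypic
components. Hence it is a subvariation \cite[1.13]{D2}. It has no local monodromy along $S\setminus S'$, so it extends to
$S$ \cite[\S9]{Gr}.
\qed

Suppose now that $\rho,\rho'$ are non-exceptional of Euler type and that Theorem \ref{main} fails for them and some $Z\subset S^0$.
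If part 1 fails we take $\rho'=\rho$. By forming a disjoint union we may assume that both occur in the same $\End V_\alpha$.
We fix $X$, the $u_i$, $Z$ and the groups $G,G'$, and let $\alpha$ vary.

Let $\cal E$ be the finite set of exceptional representations which occur in $\End V_\alpha$ for some $\alpha\in\Q^r$.
Let $\cal C$ be the set of $\chi$ for which there are simple representations of $\pi_1(S)$ in $G$ and $G'$ that
occur in $\End V_\alpha$, are not in $\cal E$, and violate part 1 or 2 for our $Z$. By assumption ${\cal C}\ne\emptyset$.
A violation depends only on which representations are dense, trivial or isomorphic on
$S$, on $Z$, and on one chosen fibre of each $f_i$. We verify the hypotheses of Lemma \ref{torsion}.

The twisted cochains of a fibre of $\pi$ form a finite complex of free modules of finite rank over
$\Z[\chi_1^{\pm1},\ldots,\chi_r^{\pm1}]$, and each generator of $\pi_1(S')$ acts by a chain map.
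So $(\C^*)^r$ is a finite union of locally closed $\Q$-subvarieties, on each of which the monodromy of $V_\alpha$ is given by
matrices of regular functions of $\chi$. Being a subquotient, being dense, being trivial and being isomorphic are constructible conditions over $\Q$.
The members of $\cal E$ are defined over $\Qb$. By Chevalley's theorem $\cal C$ is constructible and defined over $\Qb$.

The set $\cal C$ depends only on the fundamental groups involved, the maps between them, and the local systems $V_\alpha$.
Spread out all our varieties and morphisms over a $\Qb$-variety and specialise to a general $\Qb$-point.
By generic local triviality \cite{Ve} these data do not change. So in verifying the remaining hypothesis we may assume that
everything is defined over $\Qb$.

By \cite{D1}, $V_\alpha$ corresponds to the algebraic Gauss--Manin connection of
$({\cal O}_X,\ d-\sum_i\alpha_i\,du_i/u_i)$, which has regular singularities. Conjugation by $\sigma\in\Aut(\C/\Qb)$ turns it into the
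Gauss--Manin connection for $\sigma(\alpha)$. Conjugation of regular connections commutes with restriction and
tensor operations. It preserves subquotients, triviality and isomorphism, and it conjugates the differential Galois groups,
which are the Zariski closures of the monodromy groups. On $S'$ the members of $\cal E$ are composition factors of connections over $\Qb$,
so each of them is fixed up to isomorphism. Hence $\exp(2\pi i\alpha)\in\cal C$ implies $\exp(2\pi i\sigma(\alpha))\in\cal C$.

Lemma \ref{torsion} now gives a violation with $\alpha\in\Q^r$. By Lemma \ref{rational} the representations in it are of Hodge type.
They are not in $\cal E$, so they are not exceptional. This contradicts Section \ref{hodge}, and the proof of Theorem \ref{main} is complete.
\qed

{\bf Proof} of Corollary \ref{transf}. Construct $W_j$ and $W_j^0$ in $S_1\times S_2$ as in the proof of Corollary \ref{special}, and keep
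those which dominate both factors. A dominant map has image of finite index on fundamental groups.
So $\rho_1,\rho_2$ pull back to simple representations of Euler type on the smooth locus of $W_j$, and they are dense on $Z$.
We exclude those $\rho_i$ for which one of these pullbacks is exceptional. They are finite in number, because $G$ has trivial centre and so
a simple representation is determined by its restriction to a subgroup of finite index.
A dense open subset of $Z$ lies in some $W_j^0$, and we apply part 2 of Theorem \ref{main}.
\qed

\section{Non-resonant systems}
It remains to prove Theorem \ref{hyper}. Let $\alpha$ be non-resonant. By Theorem \ref{gkz} the Zariski closure of the monodromy
group is reductive, so $\s(\alpha)$ is semisimple of dimension at most $n={\rm Vol}(A)^2$. Its group of outer automorphisms
has order at most some $k=k(n)$. Let $S\to U$ be the finite cover given by the intersection of all subgroups of index $\le k$ in $\pi_1(U)$.
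Then $\pi_1(S)$ acts on $\s(\alpha)$ by inner automorphisms, with Zariski dense image in the adjoint group.
So the factors of $H_A(\alpha)$ are pairwise non-isomorphic simple representations of $\pi_1(S)$.
They are of Euler type by Theorem \ref{gkz}.

Apply Theorem \ref{main} to $S$ and $n$, and take the exceptional representations as our list.
Consider the tangent vectors of $S$ which lie over $S\setminus S^0$, or are killed by $df_i$ for some non-constant $f_i$.
Let $E$ be the Zariski closure of their image in the tangent bundle of $U$. It is a proper subset.

Suppose $C$ has a tangent vector outside $E$. Then a component of its preimage in $S$ contains a smooth curve $Z\subset S^0$
which lies in no fibre of a non-constant $f_i$. A constant $f_i$ plays no role, since no simple representation is trivial on a dense open set.
By part 1 of Theorem \ref{main} every factor is dense on $Z$. By part 2 the factors are pairwise non-isomorphic on $Z$, so they are jointly dense.
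Hence the monodromy Lie algebra $\h$ of $C$ projects onto $\s(\alpha)$. The full monodromy Lie algebra is the sum of $\s(\alpha)$
and its centre, so $[\h,\h]=\s(\alpha)$.

Finally, suppose that $H_A(\alpha)$ is irreducible on all finite covers. Then the full Lie algebra acts irreducibly and its centre acts by scalars.
So $\s(\alpha)$ acts irreducibly, and the system is irreducible on $C$.
\qed

\end{document}
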